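# Two-sided resolvent bounds for all accretive Schrödinger operators, and a resolution of the Helffer–Nier conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-(\nabla-iA)^2+V$ on an arbitrary open set, with $V$ complex, locally integrable and $\operatorname{Re}V\ge0$. We determine the norm and the singular value counting function of the resolvent, up to dimensional constants, and give a necessary and sufficient condition for its compactness. When $A=0$, the norm of $H^{-1}$ is also comparable to the supremum norm of the solution of $Hw=1$. For the Kramers–Fokker–Planck operator, a compactness criterion was conjectured by Helffer and Nier. We prove their conjecture when the Hessian of the potential is bounded below. We disprove it for potentials whose Hessian grows arbitrarily slowly, and for a polynomial.

## 1. Introduction and results

### 1.1 Previous work on Schrödinger operators

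Bellis [B] considered $P=-h^2\Delta+V$ with $\operatorname{Re}V\ge0$, bounded derivatives of order at least two, and $|\operatorname{Im}V|-T\lesssim|\nabla\operatorname{Im}V|^2$. He proved
$$\|(P-z)^{-1}\|\lesssim h^{-2/3}(|z|-T)^{-1/3}\tag{1.1}$$
in a parabolic neighbourhood of the imaginary axis. The underlying question is which feature of a complex potential determines the size of the resolvent.

The sharpest known answers require regularity and structure. They cover finite type conditions [DSZ, HNo], regular one-dimensional potentials [AS], and Morse or homogeneous critical points [CG, ABM]. Wei [W] gave a one-sided bound for rough potentials in dimension one.

For real $V\ge0$ there is a complete theory in terms of capacity. It is due to Molchanov [M] and Maz'ya–Shubin [MS], and to Kondratiev–Maz'ya–Shubin [KMS] with magnetic fields. Molchanov's criterion fails for accretive potentials [T1]. In dimension one, Tumanov [T2] found a necessary condition for compactness of the resolvent, and proved it sufficient for a class of strictly sectorial operators. I know of no previous criterion covering all accretive potentials, even in dimension one.

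### 1.2 The general criterion

Let $\Omega\subset\mathbb R^n$ be any nonempty open set, and let
$$A\in L^2_{\rm loc}(\mathbb R^n;\mathbb R^n),\qquad V\in L^1_{\rm loc}(\mathbb R^n;\mathbb C),\qquad \operatorname{Re}V\ge0 .$$
Put $D=\nabla-iA$. Let $H=-D^2+V$ be the m-accretive Dirichlet realization in $L^2(\Omega)$, constructed in Section 2.

For a ball $B$ of radius $r$ and a compact set $F\subset\overline B$, put
$$\operatorname{cap}F=\inf\Big\{\int|\nabla\theta|^2:\ \theta\in C_c^\infty(2B;[0,1]),\ \theta=1\text{ near }F\Big\}.$$
Compactly supported Lipschitz functions with $\theta\ge1$ on $F$ give the same infimum. Fix any $\gamma\in(0,1)$. Call $F$ *negligible* if $\overline B\setminus\Omega\subset F$ and $\operatorname{cap}F\le\gamma\operatorname{cap}\overline B$. For $U=B\setminus F$ define
$$e(U)=\sup\Big\{\Big|\int V\phi\Big|:\ \phi\in C_c^\infty(U),\ |\phi|\le1,\ \int|\nabla\phi|^2\le r^{n-2}\Big\},$$
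$$m(U)=\inf\Big\{\int_U|D\omega|^2:\ \omega\in C^\infty(U;\mathbb C),\ |\omega|=1\Big\},$$
$$\mathcal M(B)=\inf_{F\text{ negligible}}\big(e(B\setminus F)+m(B\setminus F)\big),\qquad \inf\emptyset=\infty .$$

The gauge term $m$ comes from [KMS] and vanishes if $A=0$. Without the gradient constraint, $e(U)$ would be Molchanov's quantity $\int_U|V|$. The constraint is the new ingredient. It accounts for cancellation in $\operatorname{Im}V$.

Call $B$ *transparent* if $\mathcal M(B)\le r^{n-2}$. We use three quantities, each of which may be infinite:

- $\rho(V)$ is the supremum of the radii of transparent balls.
- $\mathcal N(r)$ is the supremum of the number of disjoint transparent balls of radius $r$.
- $N(\mu)$ is the rank of the spectral projection of $(H^*H)^{1/2}$ on $[0,\mu]$.

**Theorem 1.** There is $C=C(n,\gamma)$ such that the following hold for all $\Omega,A,V$ as above.

(a) For every $r>0$,
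$$C^{-1}N(C^{-1}r^{-2})\le\mathcal N(r)\le C\,N(Cr^{-2}).$$

(b) If $\operatorname{Re}z\le0$, then $H-z$ is invertible if and only if $\rho(V-z)<\infty$, and
$$C^{-1}\rho(V-z)^2\le\|(H-z)^{-1}\|\le C\rho(V-z)^2 .$$

(c) $H$ has compact resolvent if and only if $\mathcal M(B(x,r))\to\infty$ as $|x|\to\infty$, for every $r>0$.

Here are three consequences.

*The parabolic region.* By the Neumann series, $\|(H-\sigma-i\tau)^{-1}\|\asymp\rho(V-i\tau)^2$ whenever $|\sigma|\le c\,\rho(V-i\tau)^{-2}$. Section 4 computes $\rho$ for smooth potentials and recovers (1.1).

*Dissipation time.* Let $t_*=\inf\{t:\|e^{-tH}\|\le\frac12\}$ and $\Psi^{-1}=\sup_{\tau\in\mathbb R}\|(H-i\tau)^{-1}\|$. Wei [W] proved $\|e^{-tH}\|\le e^{\pi/2-t\Psi}$ for all m-accretive operators. The Laplace transform gives $\Psi^{-1}\le2t_*$. Hence
$$t_*\asymp\sup_{\tau\in\mathbb R}\rho(V-i\tau)^2 .$$
For imaginary $V$, this determines the enhanced dissipation time of an arbitrary shear flow with cross-section $\Omega$.

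*Dimension one.* Let $A=0$ and $S'=V$. If $\gamma<\frac12$, only the empty set can be negligible. Then $\mathcal M(I)=r^{-1/2}\min_c\|S-c\|_{L^2(I)}$ for intervals with $\overline I\subset\Omega$. So on a line or half-line the resolvent is compact exactly when this quantity tends to infinity for intervals of each fixed length. Thus Tumanov's necessary condition [T2, Theorem 1] is sufficient for every accretive potential.

For $A=0$ there is a second description. A *landscape function* is a bounded distributional solution of $-\Delta w+Vw=1$ in $\Omega$ such that $\chi w\in H_0^1(\Omega)$ for all $\chi\in C_c^\infty(\mathbb R^n)$.

**Theorem 2.** Let $A=0$. Then $H$ is invertible if and only if a landscape function $w$ exists. In that case $w$ is unique, and
$$\tfrac16\|H^{-1}\|\le\|w\|_\infty\le C(n)\|H^{-1}\|.$$

For real $V\ge0$ this comparison is known and rests on positivity of the Green function [BC, V]; see also [FM]. No such positivity is available here.

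### 1.3 The Helffer–Nier conjecture

Estimate (1.1) was modelled on estimates in [HSS] for the Kramers–Fokker–Planck operator. For real $\Phi\in C^\infty(\mathbb R^n)$, let $K$ and $W$ be the closures from $C_c^\infty$ of
$$K=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v-\Delta_v+\tfrac{|v|^2}4-\tfrac n2,\qquad W=-\Delta+\tfrac14|\nabla\Phi|^2-\tfrac12\Delta\Phi .$$
The operator $K$ is m-accretive in $L^2(\mathbb R^{2n})$, and the Witten Laplacian $W$ is self-adjoint in $L^2(\mathbb R^n)$ [HN].

Helffer and Nier conjectured that $K$ has compact resolvent if and only if $W$ does [HN, Conjecture 1.2]. They proved "only if" [HN, Theorem 1.1]. The converse is known under symbol-type conditions [HeN, HN], under bounds on the Hessian or its positive eigenvalues in terms of the gradient [L1, L2], and for certain homogeneous potentials [BS]. See [ABL] for a recent discussion. To my knowledge the general case has remained open.

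**Theorem 3.**

(a) Suppose $\nabla^2\Phi\ge-C$. Then the conjecture holds. Each of $K$ and $W$ has compact resolvent if and only if $|\nabla\Phi(x)|\to\infty$ as $|x|\to\infty$.

(b) The conjecture is false in general. Let $\beta(t)\to\infty$ arbitrarily slowly. There is $\Phi\in C^\infty(\mathbb R)$, with $e^{-\Phi}\in L^1$ and $|\Phi''(x)|\le\beta(|x|)$ for large $|x|$, such that $W$ has compact resolvent but $\|Kf_k\|\to0$ for an orthonormal sequence $f_k$.

(c) The conjecture is false for the polynomial $\Phi(x,y)=(1+y^2)^3x^3-3(1+y^2)x$ on $\mathbb R^2$.

By (b), the constant lower bound in (a) cannot be replaced by any function tending to $-\infty$. In (b), exponential return to equilibrium fails as well. Indeed, if $\Pi$ is the orthogonal projection onto $e^{-\Phi/2-v^2/4}$, testing on $f_k$ gives $\|e^{-tK}-\Pi\|\ge1$ for all $t\ge0$. The polynomial in (c) is not bounded below, and I do not settle the case of confining polynomials.

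Throughout, $\|\cdot\|$ is the $L^2$ norm, $\|\cdot\|_E$ is the $L^2(E)$ norm, and functions on $\Omega$ are extended by zero.

## 2. The operator $H$

The construction uses truncation, as in Brezis–Kato [BK]. Let $\mathcal H$ be the closure of $C_c^\infty(\Omega)$ in the norm $\|Du\|+\|u\|$. Let $L$ be the self-adjoint operator with form $\|Du\|^2$ on $\mathcal H$. We use the standard diamagnetic inequalities (see [HS])
$$|\nabla|u||\le|Du|,\qquad |e^{-tL}f|\le e^{t\Delta}|f|,\tag{2.1}$$
where $\Delta$ is the Laplacian on $\mathbb R^n$.

A bounded $u\in\mathcal H$ belongs to $H^1_{\rm loc}(\mathbb R^n)$. It is also the limit, in $\mathcal H$ and almost everywhere, of a *uniformly bounded* sequence in $C_c^\infty(\Omega)$. To see this, replace approximants $u_j$ by $u_j\zeta(|u_j|^2)$, where $\zeta\in C_c^\infty(\mathbb R)$ equals $1$ near $[0,\|u\|_\infty^2]$, and use $\nabla|u_j|^2=2\operatorname{Re}(\bar u_jDu_j)$.

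Let $\mathcal C$ consist of the bounded $u\in\mathcal H$ for which some $f\in L^2(\Omega)$ satisfies
$$\int Du\cdot\overline{D\psi}+\int Vu\bar\psi=\int f\bar\psi\qquad(\psi\in C_c^\infty(\Omega)).\tag{2.2}$$
Set $Hu=f$. By the approximation just described, (2.2) extends to bounded $\psi\in\mathcal H$ with bounded support. Taking $\psi=\chi^2u$ with $\chi$ a real cutoff gives
$$\|D(\chi u)\|^2\le\operatorname{Re}\int\chi^2f\bar u+\|u\nabla\chi\|^2.\tag{2.3}$$
Letting $\chi\to1$, we obtain
$$\|Du\|^2\le\operatorname{Re}\langle Hu,u\rangle.\tag{2.4}$$

Let $g\in L^2\cap L^\infty$ and $\mu>0$. The functions $(L+V1_{\{|V|\le k\}}+\mu)^{-1}g$ are bounded in $\mathcal H$. By (2.1) and Trotter's formula they are dominated by $(\mu-\Delta)^{-1}|g|$. A subsequence converges weakly in $\mathcal H$ and weak-$*$ in $L^\infty$. Its limit $u_\mu$ satisfies
$$u_\mu\in\mathcal C,\qquad (H+\mu)u_\mu=g,\qquad|u_\mu|\le(\mu-\Delta)^{-1}|g|.\tag{2.5}$$
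As $\mu\to\infty$, both $\|Du_\mu\|$ and $\|u_\mu\|_\infty$ tend to zero, so (2.2) gives $\mu u_\mu\rightharpoonup g$. Hence $\mathcal C$ is dense.

Thus $H|_{\mathcal C}$ is densely defined and accretive, and $H+1$ has dense range. Its closure, again denoted by $H$, is m-accretive. Inequality (2.4) and the domination in (2.5) extend by continuity. We record three further facts.

1. If $\chi$ is smooth and $\chi,\nabla\chi,\Delta\chi$ are bounded, then multiplication by $\chi$ preserves $\mathcal C$ and $\operatorname{Dom}H$, and
$$H(\chi u)=\chi Hu-2\nabla\chi\cdot Du-u\Delta\chi.\tag{2.6}$$
In particular, the elements of $\mathcal C$ with bounded support form a core.

2. By (2.2) on these cores, the operator with potential $\bar V$ is contained in $H^*$. Both are m-accretive, so they are equal.

3. For $u\in\operatorname{Dom}H$, domination gives $|u|\le(\mu-\Delta)^{-1}(\mu|u|+|Hu|)$. Equivalently, $\mu(\mu-\Delta)^{-1}(\Delta|u|+|Hu|)\ge0$. Letting $\mu\to\infty$ gives Kato's inequality $-\Delta|u|\le|Hu|$ on $\mathbb R^n$. The mean value inequality then yields, for $s>0$ and almost every $x$,
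$$|u(x)|\le Cs^{-n/2}\|u\|_{B(x,s)}+s^2\|Hu\|_\infty.\tag{2.7}$$

## 3. Proof of Theorem 1

Dilating a ball of radius $r$ to the unit ball multiplies $A$, $V$ and $\mathcal M$ by $r$, $r^2$ and $r^{2-n}$ respectively. So in the next two proofs we may take $r=1$.

**Lemma 4.** If a ball $B$ of radius $r$ is not transparent, then for all $u\in\operatorname{Dom}H$,
$$\|u\|_{2B}\le C\big(r\|Du\|_{2B}+r^2\|Hu\|_{2B}\big).$$

*Proof.* We may assume $u\in\mathcal C$. Let $a$ be the mean of $|u|$ on $2B$. By (2.1) and Poincaré's inequality, $\||u|-a\|_{2B}\le C\|Du\|_{2B}$. It therefore suffices to show that
$$\|Du\|_{2B}+\|Hu\|_{2B}<\varepsilon a$$
forces $B$ to be transparent when $\varepsilon=\varepsilon(n,\gamma)$ is small.

Normalize $a=1$. By bounded approximation, choose $v\in C_c^\infty(\Omega)$ with
$$\|Dv\|_{2B}\le\varepsilon,\qquad\||v|-1\|_{2B}\le C\varepsilon,\qquad\int_B|V||u-v|\le\varepsilon .$$
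Let $F=\{x\in\overline B:|v|\le\frac12\}$. This set contains $\overline B\setminus\Omega$. Fix $\chi\in C_c^\infty(2B)$ equal to $1$ on $\overline B$. The function $2\chi(1-|v|)$ shows that $\operatorname{cap}F\le C\varepsilon^2$, so $F$ is negligible.

On $U=B\setminus F$ put $\omega=v/|v|$. Since $|Dv|^2=|\nabla|v||^2+|v|^2|D\omega|^2$, we have $m(U)\le4\varepsilon^2$.

To estimate $e(U)$, we divide the equation by $v$. Given $\phi$ admissible in the definition of $e(U)$, let $\psi=\bar\phi\,v/|v|^2\in C_c^\infty(U)$. Then
$$v\bar\psi=\phi,\qquad|\psi|\le2,\qquad|D\psi|\le2|\nabla\phi|+4|Dv| .$$
By (2.2),
$$\int V\phi=\int V(v-u)\bar\psi+\int(Hu)\bar\psi-\int Du\cdot\overline{D\psi}=O(\varepsilon).$$
Thus $\mathcal M(B)\le C\varepsilon\le1$. ∎

**Lemma 5.** If $\mathcal M(B)\le\Lambda r^{n-2}$, there is a nonzero $u\in\mathcal C$, supported in $3B$, with $\|Hu\|\le C(n,\gamma,\Lambda)\,r^{-2}\|u\|$.

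*Proof.* Choose a negligible $F$, and a gauge $\omega$ on $U=B\setminus F$, such that $e(U)+\|D\omega\|_U^2\le\Lambda+1$. Choose $\theta$ as in the definition of $\operatorname{cap}F$ with $\|\nabla\theta\|^2\le\frac{1+\gamma}2\operatorname{cap}\overline B$.

This energy bound implies $\|1-\theta\|_B^2\ge2c_0$ for some $c_0(n,\gamma)>0$. Otherwise Rellich's theorem would produce a function in $H_0^1(2B)$, equal to $1$ on $B$, with energy less than $\operatorname{cap}\overline B$.

Fix $\eta\in C_c^\infty(B;[0,1])$ with $\int_B(1-\eta^2)\le c_0$. Then $g=\eta(1-\theta)\omega$ satisfies
$$g\in C_c^\infty(U),\qquad|g|\le1,\qquad\|g\|^2\ge c_0,\qquad\|Dg\|\le C.\tag{3.1}$$
We have no control of $Vg$ in $L^2$, so we correct $g$ by setting $w=(H+1)^{-1}g$. By (2.5), $w\in\mathcal C$, $|w|\le1$ and $|Hw|\le2$. The main point is that $w$ is not small.

Let $\delta=\|w\|_{L^\infty(B)}\le1$. By (2.4),
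$$\|Dw\|^2+\|w\|^2\le\operatorname{Re}\langle g,w\rangle\le C\delta.$$
The function $\phi=w\bar g$ has compact support in $U$ and satisfies $|\phi|\le\delta$. Since $\nabla\phi=\bar g\,Dw+w\,\overline{Dg}$, we also have $\|\nabla\phi\|\le C\sqrt\delta$. Mollifying $\phi$ and using the bound on $e(U)$ gives $|\int V\phi|\le C\sqrt\delta$. Therefore
$$c_0\le\|g\|^2=\int Dw\cdot\overline{Dg}+\int(V+1)w\bar g\le C\sqrt\delta .$$
So $\delta\ge c$. Now (2.7), with $s$ a small constant, gives $\|w\|_{2B}\ge c'$.

Take $u=\chi w$, with $\chi\in C_c^\infty(3B)$ equal to $1$ on $2B$. Then $\|u\|\ge c'$, and $\|Hu\|\le C$ by (2.6). ∎

**Proof of (a).** From $k$ disjoint transparent balls of radius $r$, select at least $k/C$ whose triples are disjoint. The functions given by Lemma 5 have disjoint supports, and so do their images under $H$. Hence $\|Hu\|\le Cr^{-2}\|u\|$ on their span. This proves the right-hand inequality.

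For the left-hand inequality, assume $\mathcal N(r)<\infty$. Let $G$ be the union of all transparent balls of radius $r$. A maximal disjoint family shows that $|G|\le Cr^n\mathcal N(r)$.

Let $\|u\|=1$ and $\|Hu\|\le\varepsilon^2r^{-2}$, with $\varepsilon<1$. By (2.4), $\|Du\|\le\varepsilon/r$. Cover $\mathbb R^n$ by balls of radius $r$ whose doubles have bounded overlap. Those that meet $\mathbb R^n\setminus G$ are not transparent, so Lemma 4 gives $\|u\|_{\mathbb R^n\setminus G}\le C\varepsilon$. The spectral theorem gives $\|u-e^{-r^2L}u\|\le r\|Du\|\le\varepsilon$. For a small fixed $\varepsilon$, it follows that
$$\|1_Ge^{-r^2L}u\|\ge\tfrac12 .$$
Sum the square of this inequality over an orthonormal basis of the spectral subspace. By (2.1),
$$\tfrac14N(\varepsilon^2r^{-2})\le\|1_Ge^{-r^2L}\|_{\rm HS}^2\le\|1_Ge^{r^2\Delta}\|_{\rm HS}^2=(8\pi r^2)^{-n/2}|G|\le C\mathcal N(r).$$

**Proof of (b).** Absorb $z$ into $V$, and let $s=\inf_{\|u\|=1}\|Hu\|$. By (a), a transparent ball of radius $r$ forces $s\le Cr^{-2}$, and such a ball exists whenever $Cs<r^{-2}$. Thus $s\asymp\rho(V)^{-2}$. Since $\rho(\bar V)=\rho(V)$, the same holds for $H^*$. So $H$ is invertible exactly when $s>0$, and then $\|H^{-1}\|=1/s$.

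**Proof of (c).** The resolvent is compact if and only if $N(\mu)<\infty$ for all $\mu$. If $\mathcal M(B(x,r))\to\infty$ for every $r$, then every $\mathcal N(r)$ is finite and (a) applies. If instead $\mathcal M(B(x_j,r))$ is bounded for some $r$ and some $|x_j|\to\infty$, then Lemma 5 gives $N(\mu)=\infty$ for some $\mu$. ∎

## 4. Smooth potentials

For smooth $V$, Theorem 1 gives a formula of Fefferman–Phong type (compare [F, HNo]). No nondegeneracy is required.

**Corollary 6.** Let $P=-h^2\Delta+V$ on $\mathbb R^n$, with $\operatorname{Re}V\ge0$, $V\in C^k$ for some $k\ge1$, and $|\nabla^kV|\le\ell$. Put $\kappa=(\ell h^k)^{2/(k+2)}$. For all $h>0$ and $\operatorname{Re}z\le0$,
$$\|(P-z)^{-1}\|^{-1}+\kappa\ \asymp\ \inf_{x}\sum_{j=0}^{k-1}\big|h^j\nabla^j(V-z)(x)\big|^{2/(j+2)}+\kappa .$$
The constants depend only on $n$ and $k$. The first term is read as $0$ on the spectrum.

*Proof.* Replacing $V$ by $h^{-2}(V-z)$, we may assume $h=1$ and $z=0$. Write $q(x)$ for the sum and $s=\|P^{-1}\|^{-1}$.

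If $r^2(q(x)+\kappa)\le c$ with $c$ small, Taylor's formula gives $\int_{B(x,r)}|V|\le r^{n-2}$. This ball is then transparent. Hence $s\le C(q(x)+\kappa)$ for every $x$.

Conversely, let $r^{-2}>C(s+\kappa)$. By Theorem 1(a) there is a transparent ball $B=B(x,r)$. We must show $q(x)\le C'r^{-2}$. Rescale to $r=1$, so that $\ell\le1$. On $B$ we have $V=p+O(1)$, where $p$ is the Taylor polynomial at $x$ of degree $k-1$.

Take $g$ as in (3.1), with $\omega=1$, so that $0\le g\le1$ and $\int g\ge c_0$. Testing $V$ against $g\bar p$ gives $\int g|p|^2\le C\|p\|_B$. For nonzero polynomials of bounded degree, the measure of $B\cap\{|p|<\varepsilon\|p\|_B\}$ tends to zero with $\varepsilon$, uniformly in $p$. Therefore $\int g|p|^2\ge c\|p\|_B^2$. So $\|p\|_B\le C$, and $q(x)\le C'$. ∎

To recover (1.1), take $k=2$, so that $\kappa=O(h)$. Let $\operatorname{Re}z\le0$ and $y=|z|-T\ge Mh$. At each point, either $|V-z|\ge y/2$ or $|\operatorname{Im}V|-T\ge y/2$. In the second case Bellis's hypothesis gives $|\nabla V|\gtrsim y^{1/2}$. So the infimum is $\gtrsim h^{2/3}y^{1/3}$, which absorbs $\kappa$ when $M$ is large. The Neumann series extends the bound to $\operatorname{Re}z\le ch^{2/3}y^{1/3}$. This also removes the restriction in [B] that $|z|-T$ exceed a fixed positive multiple of $T$.

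## 5. Proof of Theorem 2

**Lower bound.** Let $w$ be a landscape function and $M=\|w\|_\infty$. Let $u\in\mathcal C$ have bounded support, with $\|u\|=1$, and put $f=Hu$.

Multiply the equation for $w$ by $|u|^2$ and the equation for $u$ by $\bar uw$. Integrate and subtract. The potential cancels, and we obtain
$$1=\int wf\bar u-\int w|\nabla u|^2+\int u\,\nabla w\cdot\nabla\bar u .\tag{5.1}$$
Next multiply the equation for $w$ by $\bar w|u|^2$, integrate and take real parts:
$$\|u\nabla w\|^2\le M+2M\|u\nabla w\|\,\|\nabla u\| .\tag{5.2}$$
Put $t=M\|f\|$ and $Y=\|u\nabla w\|\,\|\nabla u\|$. By (2.4), $M\|\nabla u\|^2\le t$. So (5.1) and (5.2) give
$$1\le2t+Y,\qquad Y^2\le t+2tY .$$
If $t\le\frac16$, then $Y\ge\frac23$ and $Y(Y-2t)\ge\frac29>t$, a contradiction. Thus $\|u\|\le6M\|Hu\|$ on a core. The same argument with $\bar w$ applies to $H^*$. Hence $H$ is invertible and $\|H^{-1}\|\le6M$.

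**Existence and upper bound.** By scaling, assume $\|H^{-1}\|=1$. Then $\|v\|\le\|Hv\|$ and $\|\nabla v\|\le\|Hv\|$ on $\operatorname{Dom}H$. We use a Combes–Thomas weight $\varphi=-\langle x-x_0\rangle/(8n)$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. For $u\in\operatorname{Dom}H$ and $v=e^\varphi u$,
$$Hv=e^\varphi Hu-2\nabla\varphi\cdot\nabla v+(|\nabla\varphi|^2-\Delta\varphi)v .\tag{5.3}$$
The last two terms have total norm at most $\frac12\|Hv\|$. Therefore
$$\|e^\varphi u\|_{H^1}\le4\|e^\varphi Hu\| .$$

Apply this to $w_R=H^{-1}1_{\Omega\cap B(0,R)}$ and to differences of these functions. It shows that $w_R$ converges in $H^1_{\rm loc}(\mathbb R^n)$ as $R\to\infty$, and that $\|w_R\|_{B(x_0,1)}\le C(n)$ for every $x_0$. By (2.7), $\|w_R\|_\infty\le C(n)$. Then $(H+1)w_R$ is bounded, so $w_R\in\mathcal C$ by (2.5). Passing to the limit in (2.2) gives a landscape function bounded by $C(n)$.

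**Uniqueness.** Let $u$ be the difference of two landscape functions. The computation (2.3) bounds $\nabla u$ uniformly in $L^2$ on unit balls. So $v=e^\varphi u$ lies in $\mathcal C$ and satisfies (5.3) with the first term on the right equal to zero. Then $\|Hv\|\le\frac12\|Hv\|$, and $v=0$. ∎

## 6. Proof of Theorem 3

Write $K=X+\mathcal O$, where $X=v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v$ and $\mathcal O$ is the harmonic oscillator in $v$. Recall that
$$\langle Wu,u\rangle=\int|\nabla f|^2e^{-\Phi}\qquad\text{for }u=fe^{-\Phi/2},\ f\in C_c^\infty .\tag{6.1}$$
By local ellipticity, $W$ has compact resolvent if its form is bounded below by a continuous function tending to $+\infty$.

### 6.1 Proof of (a)

By [HN, Theorem 1.1], if $K$ has compact resolvent then so does $W$. Two implications remain.

**If $W$ has compact resolvent, then $|\nabla\Phi|\to\infty$.** Suppose $|\nabla\Phi(x_k)|\le C$ with $|x_k|\to\infty$. The Hessian bound gives $\frac{d}{dt}\Phi(x_k+ty)\ge-C$ for $|y|\le2$ and $0\le t\le1$. So $\Phi(x_k+y)\ge\Phi(x_k+y/2)-C$, and
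$$\int_{B(x_k,2)}e^{-\Phi}\le C\int_{B(x_k,1)}e^{-\Phi}.$$
Fix $\chi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. By (6.1), the functions $\chi(x-x_k)e^{-\Phi/2}$ have bounded Rayleigh quotients. Their supports go to infinity, so the resolvent of $W$ is not compact.

**If $|\nabla\Phi|\to\infty$, then $K$ has compact resolvent.** For $f\in C_c^\infty$, put $Q(f)=\|Kf\|^2+\|f\|^2$. Taking $\operatorname{Re}\langle Kf,f\rangle$ gives
$$\|\nabla_vf\|^2+\|\langle v\rangle f\|^2\le CQ(f).\tag{6.2}$$
We use a bounded multiplier, as in [B, L2]. Ours is not built from $\nabla\Phi$, which is why no upper bound on the Hessian is needed.

Let $B$ be a unit ball with $R=\inf_{2B}|\nabla\Phi|>0$, and let $p$ minimize $\Phi$ on $\overline{2B}$. For $x\in B$, following $-\nabla\Phi/|\nabla\Phi|$ for unit time shows that $\Phi(x)-\Phi(p)\ge R$. Taylor's formula and the Hessian bound then give
$$\nabla\Phi(x)\cdot(x-p)\ge R-C\qquad(x\in B).$$
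Set $g=\arctan(v\cdot(x-p))$. For $x\in B$ we have $|g|\le\pi/2$, $|\nabla_vg|\le3$, and
$$-Xg=\frac{\nabla\Phi\cdot(x-p)-|v|^2}{1+(v\cdot(x-p))^2}\ge\frac{R}{9\langle v\rangle^2}-C\langle v\rangle^2 .$$
If $f$ is supported in $B\times\mathbb R^n$, integration by parts and (6.2) give
$$-\int(Xg)|f|^2=2\operatorname{Re}\langle Kf-\mathcal Of,gf\rangle\le CQ(f).$$
Hence $R\|\langle v\rangle^{-1}f\|^2\le CQ(f)$, and
$$\|f\|^2\le\|\langle v\rangle^{-1}f\|\,\|\langle v\rangle f\|\le CR^{-1/2}Q(f).$$

Take a partition $\sum\chi_j(x)^2=1$ by lattice translates of a function supported in a unit ball. Since $[K,\chi_j]=v\cdot\nabla\chi_j$, (6.2) gives $\sum Q(\chi_jf)\le CQ(f)$. Thus the set $\{f:Q(f)\le1\}$ has uniformly small $L^2$ tails in $x$. By (6.2), the same holds in $v$.

Finally, Hörmander's subelliptic estimate [Hö] gives $\|f\|_{H^\varepsilon}^2\le CQ(f)$, for some $\varepsilon>0$, when $f$ is supported in a fixed compact set. Commutators with cutoffs are controlled by (6.2). So $\{Q\le1\}$ is precompact in $L^2$. ∎

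### 6.2 Proof of (b)

The idea is to use narrow wells. Narrowing a well makes $W$ large there. It has no such effect on $K$, because $X$ annihilates every function of the energy supported in that well.

Let $\psi\in C^\infty(\mathbb R)$ be even and convex, with $\psi''$ and $\psi'''$ bounded and $\psi'(x)\to\infty$ as $x\to\infty$. Put
$$b=\tfrac14\log(1+\psi'^2),\qquad\Phi=\psi+b\cos\psi .$$
For example, $\psi=x^2/2$ gives the real analytic potential
$$\Phi(x)=\tfrac{x^2}2+\tfrac14\log(1+x^2)\cos\tfrac{x^2}2 .$$
In general, $b'$ and $b''$ are bounded, $b'\psi'\ge0$, and $e^{-\Phi}\in L^1$. Also $|\Phi''|\le C(1+|\psi'|)^3$. Taking $\psi''$ to be a sum of sufficiently widely spaced translates of a fixed bump gives $|\Phi''(x)|\le\beta(|x|)$ for large $|x|$.

**$W$ has compact resolvent.** Let $\Phi_0=\psi+b$, so that $\Phi_0-2b\le\Phi\le\Phi_0$. For $u=fe^{-\Phi/2}$, apply (6.1) to both $\Phi$ and $\Phi_0$:
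$$\langle Wu,u\rangle\ge\int|f'|^2e^{-\Phi_0}\ge\int\Big(\frac{\Phi_0'^2}4-\frac{\Phi_0''}2\Big)|f|^2e^{-\Phi_0}\ge\int\Big(\frac{\psi'^2e^{-2b}}4-C\Big)|u|^2 .$$
The last weight tends to infinity, since $e^{2b}=(1+\psi'^2)^{1/2}$.

**Quasimodes for $K$.** For large $k$, let
$$I_k=\{x>0:\ 2\pi k\le\psi(x)\le2\pi(k+1)\}.$$
Then $|I_k|\to0$, so $\psi'$ and $b$ vary by $o(1)$ on $I_k$. Let $b_k=\min_{I_k}b$, which tends to infinity. On $I_k\times\mathbb R$ put
$$E=\tfrac{v^2}2+\Phi(x)-2\pi k=\tfrac{v^2}2+b_k\cos\psi+O(1).$$
Fix a smooth $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-\frac12,\infty)$. Define
$$f_k=1_{I_k}(x)\,\chi(E)\,e^{-E/2}.$$
Since $E>0$ at the endpoints of $I_k$, these functions are in $C_c^\infty$ and have disjoint supports. Since $XE=0$,
$$Kf_k=\mathcal Of_k=\big(v^2\chi'(E)-v^2\chi''(E)-\chi'(E)\big)e^{-E/2}\quad\text{on }I_k\times\mathbb R .$$
This is supported where $-1\le E\le-\frac12$, and there $v^2\le Cb_k$. Thus $\|Kf_k\|^2\le Cb_k^{5/2}|I_k|$.

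On a fixed proportion of $I_k$ we have $\cos\psi\le-\frac12$. For such $x$ and $|v|\le1$, we have $E\le-b_k/2+C$. Thus $\|f_k\|^2\ge c\,e^{b_k/2}|I_k|$. It follows that $\|Kf_k\|/\|f_k\|\to0$. ∎

### 6.3 Proof of (c)

Write $\Phi=p(s)$, with $p(s)=s^3-3s$ and $s=(1+y^2)x$.

**$W$ has compact resolvent.** The operator $W_p=-\partial_s^2+p'^2/4-p''/2$ on $L^2(\mathbb R)$ is nonnegative and satisfies $W_p\ge s^2-C$, so it has compact resolvent. Its kernel is trivial because $e^{-p/2}\notin L^2$. Hence $W_p\ge c>0$. Combining the two lower bounds gives $W_p\ge c'(1+s^2)$.

Drop the $y$-derivative in (6.1), and use this inequality for each fixed $y$:
$$\langle Wu,u\rangle\ge c'\int(1+y^2)^2(1+s^2)|u|^2\ge c'\int(1+x^2+y^2)|u|^2 .$$

**$K$ does not have compact resolvent.** Let $E=v_1^2/2+p(s)$. Take $\chi$ as in Section 6.2 and a nonzero $\theta\in C_c^\infty(-1,1)$. For $k\ge1$, put
$$f_k=1_{\{s>0\}}\,\chi(E)\,\theta(y-3k)\,\theta(v_2).$$
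On its support, $s$ lies in a fixed compact subset of $(0,\sqrt3)$, and $v$ is bounded. So the $f_k$ belong to $C_c^\infty$, and their supports are disjoint and have measure $O(k^{-2})$.

On these supports,
$$\partial_y\Phi=\frac{2y}{1+y^2}\,s\,p'(s)$$
is bounded. Consequently $XE=v_2\,\partial_y\Phi$, $Xy=v_2$ and $Xv_2=-\partial_y\Phi$ are bounded. So $Xf_k$ is bounded uniformly in $k$. The same holds for $\mathcal Of_k$, which involves only $v$-derivatives. Hence $\|Kf_k\|^2\le Ck^{-2}$.

Since $p(1)=-2$, we have $\chi(E)=1$ on a fixed neighbourhood of $(s,v_1)=(1,0)$. Therefore $\|f_k\|^2\ge ck^{-2}$. The normalized $f_k$ form an orthonormal sequence on which $K$ is bounded, so the resolvent of $K$ is not compact. ∎
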